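\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{claim}{Claim}
\newcommand{\one}{\mathbf{1}}

\title{Dictatorship without Non-Bossiness in Multi-Object Allocation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the allocation of $m$ indivisible goods, without money, among $n$ agents whose preferences are additive or, more generally, monotonic and responsive. Beyond two agents, the existing dictatorship theorems for this problem assume non-bossiness or a stronger condition. We assume only strategy-proofness and Pareto efficiency. At every preference profile, one agent must then receive all but $f(n)$ objects, where $f(n)$ does not depend on $m$. The function $f$ grows at least quadratically, so the bound $n-1$ known for non-bossy and neutral rules fails in general. When every agent must receive an object, as in reallocation problems, and $m$ is large relative to $n$, we obtain a complete characterization. A fixed agent takes her $m-n+1$ best objects, and the others share the remainder through a strategy-proof and efficient single-object rule.
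\end{abstract}

\noindent\textbf{Keywords:} multi-object allocation; strategy-proofness; Pareto efficiency; non-bossiness; dictatorship; responsive preferences.

\noindent\textbf{JEL Classification:} C78; D47; D71.

\section{Introduction}

We ask which rules for allocating indivisible goods are both \emph{strategy-proof} (SP) and \emph{Pareto efficient} (PE) when agents may consume several goods and money is unavailable. If every agent consumes one object, there are many such rules, including Top Trading Cycles (TTC). If agents consume bundles, the two properties are incompatible with individual rationality (S\"onmez, 1999). Designers therefore weaken one of them. Coreno and Feng (2024), for instance, characterize multi-object TTC by relaxed forms of efficiency and incentive compatibility.

The case for such compromises rests on theorems saying that SP and PE lead to dictatorship (P\'apai, 2000, 2001; Ehlers and Klaus, 2003; Hatfield, 2009). With three or more agents, these theorems also assume \emph{non-bossiness} or a stronger property. Non-bossiness forbids an agent to change the bundles of others without changing her own. It is a powerful proof device, but its normative appeal is doubtful (Thomson, 2016). It also excludes natural ways of separating those who set the terms of a trade from those who carry it out. The existing theorems thus leave open whether some bossy rule is strategy-proof, efficient, and reasonably equitable.

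We show that there is no such rule once objects are numerous. For each number $n$ of agents there is a constant $f(n)$ such that every rule satisfying SP and PE gives, at every profile, all but $f(n)$ objects to one agent (Theorem~\ref{thm:main}). Moreover, each of the remaining objects is among the $f(n)$ worst objects of some agent. No other axiom is imposed, and the result holds already for additive preferences. It is a counterpart, for indivisible goods, of the theorem of Momi (2020) that efficient and strategy-proof rules for classical exchange economies give everything to one agent.

Bossiness does have some value. Under non-bossiness and neutrality, the favored agent misses at most $n-1$ objects (P\'apai, 2000). We construct a rule satisfying SP and PE under which, at some profile, every agent misses about $n^2/8$ objects (Proposition~\ref{prop:lower}).

This slack disappears when each agent must receive at least one object, as in the model of Coreno and Feng (2024). For large $m$, the rules satisfying SP and PE are then exactly those in which a fixed dictator takes her $m-n+1$ best objects and the other $n-1$ objects are assigned by a single-object rule satisfying SP and PE (Theorem~\ref{thm:char}). In particular, if two agents each own several objects, no such rule even preserves the number of objects that each agent owns (Corollary~\ref{cor}).

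Section~\ref{sec:model} sets out the model. Sections~\ref{sec:general} and~\ref{sec:realloc} treat general allocation problems and reallocation problems, respectively. Section~\ref{sec:lit} relates the results to earlier work and states what remains open. The appendices contain the proofs and the example.

\section{Model}\label{sec:model}

There is a set $N=\{1,\dots,n\}$ of $n\ge2$ \emph{agents} and a set $O$ of $m$ indivisible \emph{objects}. A \emph{bundle} is a subset of $O$, and we write $x$ for $\{x\}$. An \emph{allocation} is a list $\mu=(\mu_i)_{i\in N}$ of pairwise disjoint, possibly empty bundles whose union is $O$. An agent \emph{misses} the objects that she does not receive.

\subsection{Preference domains}

Each agent $i$ has a strict preference $P_i$ over bundles, with weak version $R_i$. It is \emph{monotonic} if $X\mathrel{P_i}Y$ whenever $X\supsetneq Y$. It is \emph{responsive} if, for every bundle $X$ and all $y,z\notin X$, we have $(X\cup y)\mathrel{P_i}(X\cup z)$ exactly when $y\mathrel{P_i}z$. A \emph{valuation} is a function $v:O\to(0,\infty)$ such that the sums $v(X)=\sum_{x\in X}v(x)$ are distinct for distinct bundles. A preference represented by a valuation is \emph{additive}. We say that an agent reports $v$ when she reports the preference that $v$ represents.

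Throughout, the \emph{domain} is a product $\mathcal P=\prod_i\mathcal P_i$ in which each $\mathcal P_i$ contains all additive preferences and only monotonic and responsive ones. A \emph{rule} $\varphi$ maps each profile $P\in\mathcal P$ to an allocation.

\subsection{Properties of rules}

\begin{definition}
A rule $\varphi$ satisfies \emph{Pareto efficiency (PE)} if there are no profile $P$ and allocation $\mu\ne\varphi(P)$ with $\mu_i\mathrel{R_i}\varphi_i(P)$ for all $i$.
\end{definition}

\begin{definition}
A rule $\varphi$ satisfies \emph{strategy-proofness (SP)} if $\varphi_i(P)\mathrel{R_i}\varphi_i(P_i',P_{-i})$ for all $P\in\mathcal P$, $i\in N$, and $P_i'\in\mathcal P_i$.
\end{definition}

A rule is \emph{non-bossy} if $\varphi_i(P_i',P_{-i})=\varphi_i(P)$ implies $\varphi(P_i',P_{-i})=\varphi(P)$. It is \emph{neutral} if it commutes with relabelings of the objects. We use neither property.

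\section{General allocation problems}\label{sec:general}

Our main result bounds what all agents but one can receive together.

\begin{theorem}\label{thm:main}
For each $n$ there is a positive integer $f(n)$ with the following property. Whatever the number of objects, if $\varphi$ satisfies SP and PE, then at each profile $P$ there is an agent $i$ such that
\begin{enumerate}
\item[(i)] agent $i$ misses at most $f(n)$ objects, and
\item[(ii)] each object received by an agent $k\ne i$ is among the $f(n)$ worst objects of some agent other than $k$.
\end{enumerate}
\end{theorem}

Arguments based on non-bossiness change reports one at a time while the allocation stays fixed. Here, any change of report may reshuffle the bundles of everyone else, and all that persists is the set of options of the agent who moves. We therefore rely on an observation about those options (Lemma~\ref{lem:parallel}). Suppose that some objects always go to $i$ or $j$, and that $i$ holds enough other objects to buy them. Then $j$ cannot have a choice among them, because the terms on which $i$ can buy them would have to be the same whichever choice $j$ makes.

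The proof is an induction on the number of agents who do not regard all objects as nearly equal. It alternates between two steps. In the first, two agents with large bundles are confronted with trades in which some objects serve as money. Efficiency would force one of them to have a choice, so a counting argument shows that the same two agents rarely both hold large bundles. Moving the agents one by one then shows that this never happens. The second step excludes bundles of intermediate size for an agent with arbitrary preferences. See Appendix~\ref{app:proofs}.

A bound of $n-1$ is attained by letting one agent take her $m-n+1$ best objects and the others pick one each in turn. Bossy rules can go further.

\begin{proposition}\label{prop:lower}
Let $s\ge1$, $t=n-2s\ge1$, and $m\ge(s+1)t$. There is a rule satisfying SP and PE under which, at some profile, every agent misses at least $st$ objects. Hence $f(n)\ge n^2/8-2$ for $n\ge4$.
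\end{proposition}

The rule is given in Appendix~\ref{app:example}, and the last assertion follows by taking $s=\lfloor n/4\rfloor$. Under that rule the identity of the agent $i$ in Theorem~\ref{thm:main} also depends on the profile.

\section{Reallocation problems}\label{sec:realloc}

In the model of Coreno and Feng (2024), each agent $i$ owns a nonempty bundle $\omega_i$ and must receive a nonempty bundle. Call a rule \emph{inclusive} if it always gives every agent at least one object. By monotonicity, an allocation that Pareto dominates one with nonempty bundles also has nonempty bundles. Their notion of efficiency therefore agrees with ours for inclusive rules.

\begin{definition}
A rule is a \emph{quota dictatorship} if there is an agent $i^*$ such that (i) she always receives her $m-n+1$ best objects, and (ii) for each of her reports, the remaining $n-1$ objects are assigned to the other agents, one each, by a rule that satisfies SP and PE for those agents and objects.
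\end{definition}

\begin{theorem}\label{thm:char}
Let $m\ge12n^3f(n)$. An inclusive rule satisfies SP and PE if and only if it is a quota dictatorship.
\end{theorem}

The only room left for bossiness is in the assignment of the dictator's $n-1$ worst objects.

A rule satisfies \emph{balancedness} (BAL) if each agent $i$ always receives $|\omega_i|$ objects. It satisfies \emph{individual rationality} (IR) if she always finds her bundle at least as good as $\omega_i$. It satisfies the \emph{worst-endowment lower bound} (WELB) if she never receives an object that she ranks below all objects in $\omega_i$. TTC has all three properties on the responsive domain (Coreno and Feng, 2024).

\begin{corollary}\label{cor}
Let $m\ge12n^3f(n)$. On any domain containing the additive preferences, an inclusive rule satisfying SP and PE violates WELB and IR. It also violates BAL if at least two agents own more than one object.
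\end{corollary}

\begin{proof}
The restriction of the rule to additive profiles is a quota dictatorship, which gives the claim about BAL. Take $k\ne i^*$, and let both $k$ and $i^*$ rank the objects of $\omega_k$ highest. As $|\omega_k|\le m-n+1$, the dictator takes all of $\omega_k$. Agent $k$ receives one object, which is worse than each object she owns.
\end{proof}

The violation of IR was known (S\"onmez, 1999). The corollary shows that the conflict remains when IR is replaced by a requirement on bundle sizes alone.

\section{Related literature and discussion}\label{sec:lit}

The closest result is that of P\'apai (2000). For strict monotonic preferences, she shows that SP, PE, non-bossiness, and neutrality lead to serial dictatorships in which only the first agent may receive more than one object. P\'apai (2001), Ehlers and Klaus (2003), Hatfield (2009), and Monte and Tumennasan (2015) obtain sequential dictatorships in related models, using non-bossiness or group strategy-proofness. Babaioff and Manaker Morag (2024) dispense with PE but keep non-bossiness and neutrality; see also Chernulich and Yenmez (2026). With two agents, non-bossiness is automatic when all objects are assigned. Klaus and Miyagawa (2002) prove a two-agent dictatorship theorem, and Amanatidis et al.\ (2017) describe all strategy-proof rules for two additive agents. We know of no earlier dictatorship theorem for this problem that covers three or more agents under SP and PE alone.

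For divisible goods, Zhou (1991) and Schummer (1997) prove dictatorship with two agents. Satterthwaite and Sonnenschein (1981) observe that with more agents the report of one can select the dictator, and our example builds on their idea. Serizawa and Weymark (2003) rule out minimum consumption guarantees, and Momi (2017, 2020) shows that one agent receives everything at each profile. These arguments vary consumption bundles continuously. Their conclusion is also false for indivisible goods, as Proposition~\ref{prop:lower} illustrates.

Our proofs use option sets in the manner of Barber\`a and Peleg (1990) and the convex indirect utility functions of Rochet (1987). The tiered valuations below are a version of the ``strong desire'' of Amanatidis et al.\ (2017).

The results have three limitations. First, our proof gives $f(n)=2^{2^{O(n)}}$, far above the quadratic lower bound. Second, we do not know whether Theorem~\ref{thm:char} holds for every $m>n$. It fails for $m=n$, where TTC satisfies SP and PE (Ma, 1994). Third, some richness of the domain is needed: under lexicographic preferences, serial dictatorships with arbitrary quotas satisfy SP and PE.

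\appendix
\section{Proofs}\label{app:proofs}

\subsection{Preliminaries}

Let $\varphi$ satisfy SP and PE. The \emph{menu} of agent $i$ at $P_{-i}$ is $\{\varphi_i(P_i,P_{-i}):P_i\in\mathcal P_i\}$. SP and monotonicity give the following.

\begin{fact}\label{fact}
Each agent receives her best bundle in her menu. No bundle in a menu is a proper subset of another.
\end{fact}

Let $D_1,\dots,D_k$ be disjoint bundles. A valuation has \emph{tiers} $(D_1,\dots,D_k)$ if, for each $j$, any two distinct subsets of $D_j$ differ in value by more than the value of $O\setminus(D_1\cup\dots\cup D_j)$. Bundles are then compared first on $D_1$, then on $D_2$, and so on. If some bundle in her menu contains $D_1$, the agent receives all of $D_1$. Values within each tier can be prescribed up to scale. Values \emph{close to} given numbers are obtained by an arbitrarily small perturbation that removes ties.

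An agent is \emph{flat} on $Y\subseteq O$ if she reports a valuation $v$ with $v(y)<(1+1/|Y|)v(y')$ for all $y,y'\in Y$. If the least value on $Y$ is scaled to $1$, any $j$ objects of $Y$ are then worth at least $j$ and less than $j+1$. Flatness passes to subsets of $Y$ and survives small perturbations.

We write $\one_X$ for the incidence vector of $X$. Given two menus $M,M'$ and a valuation $u$, let $\Delta(u)=\one_S-\one_{S'}$, where $S$ and $S'$ are the $u$-best bundles in $M$ and $M'$.

\begin{lemma}\label{lem:parallel}
Let $C\subseteq O$, and let $v$ and $v+d$ be positive vectors in $\mathbb R^O$. Suppose that $d\cdot\Delta(u)=0$ for all valuations $u$ near the segment $[v,v+d]$, and that $\Delta(u)$ vanishes on $C$ for all valuations $u$ near $v+d$. Then $\Delta(u)$ vanishes on $C$ for all valuations $u$ near $v$.
\end{lemma}

\begin{proof}
The function $U(u)=\max_{S\in M}u(S)-\max_{S\in M'}u(S)$ is continuous and piecewise linear, with gradient $\Delta(u)$ at each valuation $u$. A segment that starts at a valuation contains only finitely many vectors with ties. Hence $U(u)=U(u+d)$ for all valuations $u$ near $v$, and by continuity for all vectors near $v$. Near $v+d$, the function $U$ does not depend on the coordinates in $C$. The same is therefore true near $v$.
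\end{proof}

We prove two families of statements, with constants $h_t$ and $g_t$ that depend only on $n$ and $t$.
\begin{description}
\item[$\mathsf C_t$ (concentration).] For every $Y\subseteq O$, if at most $t$ agents are not flat on $Y$, then some agent misses at most $h_t$ objects of $Y$.
\item[$\mathsf G_t$ (gap).] For every $Y\subseteq O$ and $k\in N$, if at most $t$ agents other than $k$ are not flat on $Y$, then $k$ either receives at most $g_t$ objects of $Y$ or misses at most $g_t$ of them.
\end{description}
We always have $h_t\ge10$. Note that under $\mathsf C_t$, an agent who receives more than $h_t$ objects of $Y$ is the one who misses at most $h_t$ of them.

\subsection{From gaps to concentration}

\begin{lemma}\label{lem:conc}
$\mathsf C_0$ holds, and $\mathsf G_{t-1}$ implies $\mathsf C_t$ for $t\ge1$.
\end{lemma}

Let $g=g_{t-1}$, with $g=0$ if $t=0$. Put $\kappa=24n^2$, let $c$ be the sum of the first $n^2\kappa$ primes, and set
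\[
r=20(c+ng+1),\qquad R_0=(2n)^{(n+1)^2}r,\qquad h_t=nR_0 .
\]
Fix $Y$, which we may assume has more than $h_t$ objects, and a profile at which at most $t$ agents are not flat on $Y$. Call these agents \emph{outsiders} and the rest \emph{insiders}. The reports of outsiders never change. An insider is \emph{rich} if she receives at least $r$ objects of $Y$.

\paragraph{Test valuations.}
For each pair of insiders choose $\kappa$ subsets of $Y$, called the \emph{packs} of that pair. All packs are disjoint, their sizes are distinct primes, and together they contain at most $c$ objects. We choose them to avoid each outsider's $ng+1$ best objects in $Y$. Number all packs in a fixed order. The other objects of $Y$ are \emph{money}.

A \emph{word} of insider $i$ assigns a \emph{letter} $(\alpha,\beta)\in\{-1,1\}^2$ to each of her packs, that is, to each pack of a pair containing $i$. A word and a \emph{base} $D\subseteq O\setminus Y$ determine a \emph{test valuation} as follows.
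\begin{itemize}
\item The set $D$ is the first tier. Its values do not depend on the word, and they are large enough that $D$ remains the first tier if all values in $Y$ are below $8$.
\item An object in one of her packs, of size $p$, has \emph{nominal value} $5+1/p$. All other objects of $Y$ have nominal value $1$. Objects outside $D\cup Y$ have nominal value $0$.
\item If the $\ell$th pack $\{z_1,\dots,z_p\}$ is hers and has letter $(\alpha,\beta)$, the \emph{correction} $\varepsilon^\ell(\alpha2^q+\beta2^{p+1})$ is added to the value of $z_q$.
\item A positive perturbation of still smaller order removes ties.
\end{itemize}
For small $\varepsilon$, bundles are compared first on $D$, then by nominal value, and then by the corrections on successive packs. The correction on a pack distinguishes any two subsets of equal size, and its total has the sign of $\beta$.

Among the bundles in her menu that are best on $D$, let $\rho$ be the largest number of objects of $Y$. Under a test valuation with base $D$,
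\begin{equation}\label{eq:size}
\text{she receives between $\rho-7c$ and $\rho$ objects of $Y$.}
\end{equation}
This remains true if the values of objects in her packs are moved within $(3,8)$ and all values are slightly perturbed.

Suppose that all insiders are flat on money and one of them receives more than $g$ money objects. Then $\mathsf G_{t-1}$, applied to money, shows that
\begin{equation}\label{eq:out}
\text{each outsider receives at most $g$ money objects.}
\end{equation}

\begin{claim}\label{cl:own}
Let $C$ be a pack of $\{i,j\}$, and let each insider other than $i$ make her original report or report a test valuation. Suppose that $i$ is flat on money, receives more than $g+6$ money objects, and prefers each object of $C$ to any two money objects. Then only $i$ and $j$ receive objects of $C$.
\end{claim}

\begin{proof}
Suppose $l\notin\{i,j\}$ receives $z\in C$. If $l$ is an insider, both $i$ and $l$ gain when $i$ gives two money objects for $z$. If $l$ is an outsider, then by \eqref{eq:out} some insider $l'$ holds one of $l$'s $ng+1$ best objects in $Y$, say $y$. This object is money, and $l$ prefers it to $z$. Let $l$ take $y$ and $i$ take $z$, and if $l'\ne i$, let $i$ give two money objects to $l'$. Everyone involved gains, contrary to PE.
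\end{proof}

\begin{claim}\label{cl:rare}
Fix insiders $i$ and $j$ and a base for each. Let every other insider make her original report or report a fixed test valuation. Call a pair of words \emph{good} if it makes both $i$ and $j$ rich. The fraction of good pairs is at most $(7/8)^{\kappa/2}$.
\end{claim}

\begin{proof}
Let $C=\{z_1,\dots,z_p\}$ be a pack of $\{i,j\}$. At a good pair, $C$ is divided between $i$ and $j$ by Claim~\ref{cl:own}.

\emph{Step 1: invariance.} Take two words of $j$ that form good pairs with the same word of $i$. Suppose that they agree on all packs before $C$ and that their letters at $C$ differ in at most one coordinate. We show that they lead to the same division of $C$.

Consider any menu of $j$. Keep the bundles that are best on her base, then in nominal value, and then in the corrections on the packs before $C$. This family is the same for both words. Its members have equal nominal values, and the pack sizes are distinct primes. So the numbers of objects of $C$ that they contain are congruent modulo $p$. Hence their intersections with $C$ either all have the same size or all belong to $\{\emptyset,C\}$. The correction on $C$ selects among these intersections. It follows that, whatever $i$ reports:
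\begin{enumerate}
\item[(a)] if the two letters have the same $\beta$, then $j$ receives equally many objects of $C$ under the two words;
\item[(b)] if they have the same $\alpha$, then $j$ receives the same part of $C$ under both words, or else all of $C$ under one and none under the other.
\end{enumerate}
Let $M,M'$ be the menus of $i$ under the two words, and let $v$ be her test valuation. Put $d=2\cdot\one_C$ in case (a) and $d=2(\one_{z_1}-\one_{z_2})$ in case (b). At any valuation $u$ near $[v,v+d]$, agent $i$ receives at least $r-8c>g+6$ money objects from either menu, by \eqref{eq:size}. By Claim~\ref{cl:own}, she receives exactly the part of $C$ that $j$ does not. Thus $d\cdot\Delta(u)=0$.

Near $v+d$, agent $i$ prefers $z_1$ to any six money objects, whereas $j$ prefers any six money objects to $z_1$. By PE, $i$ receives $z_1$ from both menus. In case (b) the two divisions are therefore equal. In case (a) the same reasoning gives her all of $C$. So $\Delta$ vanishes on $C$ near $v+d$, and by Lemma~\ref{lem:parallel} it does so at $v$.

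\emph{Step 2: trades.} With each division of $C$ we associate a trade. If both agents hold part of $C$, they exchange one fixed object of each part. If one agent holds all of $C$, she sells it to the other for $5p+1$ money objects. At a good pair this trade is feasible, and it leaves nominal values unchanged. Whether an agent gains from it thus depends only on her own letter at $C$, and she gains for exactly two of the four letters. By PE, the two agents do not both gain.

\emph{Step 3: counting.} At a good pair, call $C$ \emph{free for $j$} if each of the four letters occurs at $C$ in some word of $j$ that agrees with her current word on all earlier packs and forms a good pair with the word of $i$. By Step 1, all such words then lead to the same division. Agent $j$ gains from the associated trade under one of them, so $i$ loses from it.

Define the \emph{weight} of $j$ at $C$ to be $4/3$ if $C$ is not free for her. If it is free, her weight is $8/7$ when she loses from the trade and $6/7$ when she gains. Let $W_j$ be the product of her weights over the $\kappa$ packs of $\{i,j\}$, and let $W_j=0$ at pairs that are not good. Define $W_i$ symmetrically.

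Fix the word of $i$. The weight of $j$ at $C$ depends only on her letters up to and including $C$. Given the earlier letters, its average over the four letters at $C$ is at most $1$, if we count $0$ for letters that occur in no good pair. Revealing the letters in order gives $\mathbb E[W_j]\le1$ for uniformly random words. Likewise $\mathbb E[W_i]\le1$.

At a good pair, the product of the two weights at $C$ is $(8/7)^2$ if $C$ is free for both agents, and at least $(4/3)(6/7)=8/7$ otherwise. Hence $W_iW_j\ge(8/7)^\kappa$ at every good pair. The claim follows from $\mathbb E\sqrt{W_iW_j}\le1$.
\end{proof}

A \emph{stage} consists of sets $J\subseteq K$ of insiders, a base for each agent in $K$, a word for each agent in $K\setminus J$, and a set $B$ of word profiles for $J$. We require $B$ to contain at least a fraction $(2n)^{-|J|}$ of all word profiles for $J$. Agents in $K$ report test valuations, and all other agents make their original reports. The stage has \emph{level} $R$ if, at each profile in $B$, two insiders receive at least $R$ objects of $Y$ each.

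\begin{claim}\label{cl:stage}
If there is a stage of level $R\ge r$, then there is a stage of level $R/(2n)$ with a lexicographically larger pair $(|K|,|J|)$.
\end{claim}

\begin{proof}
At each profile in $B$, select two insiders as in the definition. By Claim~\ref{cl:rare}, the fraction of word profiles for $J$ at which two members of $J$ are rich is at most
\[
\tfrac12n^2(7/8)^{12n^2}\le\tfrac12n^22^{-2n^2}\le\tfrac12(2n)^{-n}.
\]
So on at least half of $B$, a selected agent lies outside $J$. Some $j\notin J$ is therefore selected on a set $B'\subseteq B$ that contains at least a fraction $(2n)^{-|J|-1}$ of the word profiles for $J$.

If $j\in K$, add $j$ to $J$ and take all profiles in $B'$ combined with all words of $j$. If $j\notin K$, fix one profile in $B'$, reset $J$ to $\emptyset$, and add $j$ to $K$ with any word. Her base is the part of her current bundle outside $Y$. Since her original report is flat on $Y$, she currently receives exactly the number $\rho$ in \eqref{eq:size}.

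In both cases, the change in $j$'s report changes the number of objects of $Y$ that she receives by at most $7c$. She thus receives at least $R-7c$ of them, and so do the other agents together. By \eqref{eq:out}, the outsiders receive at most $ng+c$ objects of $Y$. Hence another insider receives at least $(R-8c-ng)/n\ge R/(2n)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
If two insiders received $R_0$ or more objects of $Y$ each at the original profile, then $K=J=\emptyset$ would give a stage of level $R_0$. We could apply Claim~\ref{cl:stage} $(n+1)^2$ times, but $(|K|,|J|)$ takes at most $(n+1)^2$ values. So at most one insider receives that many. If an outsider receives more than $g$ objects of $Y$, she misses at most $g$ by $\mathsf G_{t-1}$. Otherwise all agents but one receive fewer than $R_0$ objects of $Y$. In either case some agent misses at most $h_t$.
\end{proof}

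\subsection{A lemma on windows}

The next lemma says that an agent cannot obtain an object that everyone else ranks high while leaving them a large set of lower objects.

A \emph{window} is a sequence of disjoint sets of objects, called \emph{rows}. In each row, $n$ distinct objects are \emph{marked}, one for each agent. We identify a window with the union of its rows. Given a window $Y$, an object $x\notin Y$, and an integer $V\ge2$, we define two kinds of agents.
\begin{itemize}
\item An agent is \emph{loose} if each row contains an unmarked object, her \emph{floor} in that row, that she ranks below $x$ and below all objects in later rows.
\item An agent is \emph{tidy} if she is flat on $Y$, prefers any $V$ objects of $Y$ to $x$, and ranks each row as follows. Her own marked object, which is her \emph{floor}, is below $x$ and below all objects in later rows. The other objects of the row are above all objects in later rows.
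\end{itemize}
A \emph{tidy order} on $Y$ exists: put the agent's marked objects at the bottom, increasing with the row, and the other objects above them, decreasing with the row. Both properties survive deleting rows and raising $V$. They also survive replacing $x$ by some $z\in Y$ and deleting the row of $z$ and all later rows.

\begin{lemma}\label{lem:window}
Assume $\mathsf C_t$, and put $h=h_t$. Let $V\ge6nh^3$ and $\nu\ge0$ be integers, let $Y$ be a window with at least $10^{\nu+1}V$ rows, and let $x\notin Y$. Suppose that each agent other than $k$ is loose or tidy. Among these agents, suppose that at most $t$ are not flat on $Y$, and that the number who are loose plus the number who are not flat on $Y$ is at most $\nu$. Then no bundle in $k$'s menu contains $x$ and is disjoint from $Y$.
\end{lemma}

\begin{proof}
We use induction on $\nu$. Put $\rho=10^\nu V$. The induction hypothesis applies to windows with at least $2\rho$ rows, with $2V$ in place of $V$. We invoke it only in cases that involve a loose agent, and these do not arise when $\nu=0$.

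Suppose $X$ is such a bundle. Let $F=X\setminus x$, and let $M_F$ consist of the bundles in $k$'s menu that contain $F$. By Fact~\ref{fact}, $X$ is the only member of $M_F$ that contains $x$.

\emph{Step 1: each member of $M_F$ contains at most $h$ objects of $Y$.} Suppose not. If $k$ reports tiers $(F,Y)$ and is flat on $Y$, she receives more than $h$ objects of $Y$. By $\mathsf C_t$, some member of $M_F$ misses at most $h$ objects of $Y$. Now let $k$ report tiers $(F,Y\cup x)$, with values close to $1$ on $Y$, in a tidy order, and close to $V+\frac12$ for $x$. She does not choose $X$. So she misses at most $h$ objects of $Y$, and some $l\ne k$ receives $x$.

If $l$ is tidy, both gain when $k$ gives $V$ objects of $Y$ for $x$. If $l$ is loose, apply the induction hypothesis to $l$ and the rows that $k$ holds entirely. It applies because the loose agent $l$ is no longer counted and $k$ is tidy. Both cases are contradictory.

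Call an object of $Y$ \emph{obtainable} if it belongs to a member of $M_F$.

\emph{Step 2: at most $h$ rows contain no obtainable object.} Otherwise let $Y_0$ consist of $h+1$ such rows. Let $k$ report tiers $(F,Y_0,\{x\})$ and be flat on $Y_0$. She receives $X$. By $\mathsf C_t$, another agent holds an entire row of $Y_0$, including her floor in that row. Both gain by exchanging this floor for $x$, contrary to PE.

\emph{Step 3: agent $k$ has $n$ different choices.} Let $Z$ consist of the first $5\rho$ rows. By Step 2, the later rows contain a set $C$ of $(n-1)h+1$ obtainable objects. Consider the largest sets of the form $S\cap C$ with $S\in M_F$. They are nonempty and have at most $h$ elements. If there are fewer than $n$ of them, delete one object of each from $C$, which lowers their size. This cannot happen $h$ times, since an obtainable object would remain. So we may assume that there are $n$ distinct largest sets $T_1,\dots,T_n$.

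Let $\tau_q$ be a valuation with tiers $(F,Z\cup C)$ whose values on $F$ do not depend on $q$. Its values are close to $1$ on $Z$, in a tidy order, close to $3h^2+2h$ on $T_q$, and close to $3h^2$ on $C\setminus T_q$. Then:
\begin{enumerate}
\item[(a)] Against the given reports, $\tau_q$ yields exactly the part $T_q$ of $C$ and at most $h$ objects of $Z$.
\item[(b)] Against any reports, if the bundles that $\tau_q$ and $\tau_{q'}$ yield each contain at most $2h+1$ objects of $Z$, then they contain equally many objects of $C$. Indeed, they agree on $F$, and $3h^2>2h^2+2h+2$, so the one with more objects of $C$ would be better under both valuations.
\item[(c)] Under $\tau_q$, any $4h^2$ objects of $Z$ are better than any one object of $C$.
\end{enumerate}
By $\mathsf C_t$ and (a), at each $\tau_q$ some agent other than $k$ misses at most $h$ objects of $Z$. There are $n$ indices, so the same agent $i$ does so at two of them, $q$ and $q'$.

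\emph{Step 4: agent $i$ is flat on $Y$.} Suppose not, so that she is loose. Let $k$ report $\tau_q$, let $S$ be $i$'s bundle, and let $Z'$ consist of the rows of $Z$ contained in $S$. Take $z\in T_q$, so that $z\notin S$. Let $i$ switch to a valuation with tiers $(S\setminus Z',Z'\cup z)$ that is flat on $Z'\cup z$. On this set it ranks her floors lowest, increasing with the row, then $z$, and then the other objects.

Since $S$ is available, she receives $S\setminus Z'$ and misses at most one object of $Z'\cup z$. Suppose she receives $z$. By Fact~\ref{fact} she misses some $y\in Z'$. As she chose this bundle over $S$, the object $y$ is one of her floors. Her bundle then contains $(S\cup z)\setminus y$, which her original preference ranks above $S$. This contradicts SP.

So she receives all of $Z'$, and some $l\ne i$ receives $z$. Apply the induction hypothesis to $l$, $Z'$, and $z$. Agent $k$ is tidy by (c), and $i$ is still loose but now flat, so the count has dropped. This is a contradiction.

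\emph{Step 5: conclusion.} Scale $i$'s valuation $v_i$ so that its least value on $Y$ is $1$. Let $Q$ be a set of $6nh^3$ objects of $Z$ that she receives at both $\tau_q$ and $\tau_{q'}$. Delete the rows that meet $Q$ from $Z$, leaving a window $Z_1$ with at least $4\rho$ rows. Put
\[
v=v_i+\one_Q,\qquad d=5h^2\,\one_C .
\]
Let $k$ report $\tau_q$ or $\tau_{q'}$, and let $i$ report $u$, where $u$ is $v_i$ or a valuation near $[v,v+d]$.

First, $i$ misses at most $2h+1$ objects of $Z$. This is clear for $u=v_i$. Otherwise, compare her bundle $S$ with the one she chooses under $v_i$, which contains $Q$. As $d(C)\le5nh^3$, the bundle $S$ contains at least $nh^3-1>h$ objects of $Q$. Were she to report tiers $(S\setminus Z,Z)$ and be flat on $Z$, she would by $\mathsf C_t$ receive some $S'\supseteq S\setminus Z$ that misses at most $h$ objects of $Z$. From $u(S)\ge u(S')$ we get $u(Z\setminus S)\le u(Z\setminus S')$. The values of $u$ on $Z$ lie between about $1$ and about $2$, so $|Z\setminus S|\le2h+1$.

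Second, only $i$ and $k$ receive objects of $C$. Agent $i$ holds at least $3\rho$ entire rows of $Z_1$. Relative to these rows and any $z\in C$, she is flat and remains loose or tidy, as before, and $k$ is tidy. Suppose a third agent $l$ receives $z$. If $l$ is tidy, she and $i$ both gain by exchanging $z$ for one of $i$'s floors. If $l$ is loose, we contradict the induction hypothesis.

Let $M,M'$ be the menus of $i$ at $\tau_q$ and $\tau_{q'}$. The two facts just proved and (b) give $d\cdot\Delta(u)=0$ near $[v,v+d]$. Near $v+d$, agent $i$ prefers each object of $C$ to any $4h^2$ objects of $Z_1$. By (c) and PE, she receives all of $C$ from both menus. Lemma~\ref{lem:parallel} shows that $\Delta$ vanishes on $C$ near $v$.

But near $v$ she chooses the same bundles as under $v_i$, because those bundles contain $Q$. By (a) and the second fact, their parts in $C$ are $C\setminus T_q$ and $C\setminus T_{q'}$, which differ.
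\end{proof}

\subsection{From concentration to gaps}

\begin{lemma}\label{lem:gap}
$\mathsf C_t$ implies $\mathsf G_t$.
\end{lemma}

\begin{proof}
Put $h=h_t$, $V=6nh^3$, $L_t=10^{2n}V$, and $g_t=3nL_t$. Suppose that at most $t$ agents other than $k$ are not flat on $Y$, and that $k$ receives a bundle $X$ with $|Y\cap X|>g_t$ and $|Y\setminus X|>g_t$.

Build a window $W\subseteq Y$ with $L_t$ rows, one row at a time, from the objects not used in earlier rows. Each row contains the worst such object of each agent other than $k$, which is that agent's floor. It also contains an object outside $X$, which will be $k$'s floor. Floors of different agents may coincide. Finally, it contains $n$ further objects, which are marked. Since $|W|\le2nL_t$, more than $nL_t$ objects of each of $Y\cap X$ and $Y\setminus X$ lie outside $W$.

Let $Y'=Y\setminus(X\cap W)$ and $D=X\setminus Y'$. If $k$ reports tiers $(D,Y')$ and is flat on $Y'$, she receives at least $|X\cap Y'|>h$ objects of $Y'$. By $\mathsf C_t$, some bundle in her menu contains $D$ and misses at most $h$ objects of $Y'$.

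Now let $k$ report the same tiers, with values close to $3$ on $X\cap Y'$ and close to $1$ on $Y\setminus X$. Let her floors be lowest in $Y'$, increasing with the row. She receives $D$ and misses at most $3h$ objects of $Y'$. In particular, she holds two objects of $Y\setminus X$. By Fact~\ref{fact} she misses some $z\in X$, and necessarily $z\in Y\setminus W$. Let $l$ receive $z$. Then $l$ is not flat on $Y$, for otherwise both would gain by exchanging $z$ for those two objects.

Keep the rows of $W$ that $k$ holds entirely. There are at least $L_t-3h\ge10^{2n-1}V$ of them. Relative to this window and $z$, every agent other than $l$ is loose. At most $t$ of these agents are not flat on it, namely $k$ and at most $t-1$ others. Agent $l$'s bundle contains $z$ and is disjoint from the window. This contradicts Lemma~\ref{lem:window} with $\nu=2n-2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

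Lemmas~\ref{lem:conc} and~\ref{lem:gap} give $\mathsf C_0,\mathsf G_0,\mathsf C_1,\dots,\mathsf G_{n-1},\mathsf C_n$ in turn. Put $L=L_{n-1}$ and $f(n)=h_n+2nL$. By $\mathsf C_n$ with $Y=O$, some agent $i$ misses at most $h_n$ objects, which proves (i).

Suppose that $k\ne i$ receives an object $x$ that is not among the $f(n)$ worst objects of any other agent. Then $m>f(n)$, so $i$ holds more than $2nL$ objects. Build a window with $L$ rows inside $\varphi_i(P)$ as in the proof of Lemma~\ref{lem:gap}, omitting $k$'s floors. The floors of each agent are among her $2nL$ worst objects in $\varphi_i(P)$, hence among her $f(n)$ worst objects in $O$. So every agent other than $k$ is loose relative to this window and $x$. This contradicts Lemma~\ref{lem:window} with $t=n-1$ and $\nu=2n-2$, and proves (ii).

Finally, the constants satisfy $\log h_{t+1}\le3\log h_t+O(n^2\log n)$, so $f(n)=2^{2^{O(n)}}$. \hfill$\blacksquare$

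\subsection{Proof of Theorem~\ref{thm:char}}

A quota dictatorship is inclusive and satisfies SP. In any Pareto improvement, each agent other than $i^*$ keeps at least one object. So $i^*$ has at most $m-n+1$ objects and must keep her bundle. PE now follows from the efficiency of the single-object rule.

Conversely, let $\varphi$ be inclusive and satisfy SP and PE. Write $f=f(n)$. Call a bundle \emph{large} if it misses at most $f$ objects and \emph{small} if it has at most $f$. The \emph{bottom} of a preference is the set of its $f$ worst objects. By Theorem~\ref{thm:main}, at each profile one agent's bundle is large and all others are small. Each small bundle in an agent's menu lies in the union of the other agents' bottoms.

\paragraph{Step 1: the same agent always receives the large bundle.}
Take profiles $P$ and $P'$, and let $W$ be the union of the bottoms of their $2n$ preferences. Greedily choose disjoint sets $B_1,\dots,B_n$ outside $W$, each of size $2n(f+1)$. Each $B_i$ is to contain, for each of the $2n$ preferences, $f+1$ of its $5n^2f$ best objects. Then choose disjoint sets $B_0$ and $H$ of size $f+1$ that avoid $W$ and the $5n^2f$ best objects of each of the $2n$ preferences. This is possible because $m\ge12n^3f$.

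Let $r_i$ be a valuation with tiers $(O\setminus(B_0\cup B_i),B_0,B_i)$ that is flat on the first tier and ranks $H$ highest. Let $r^*$ be flat on $O$ and rank $B_0$ lowest and $H$ next. Each of these valuations prefers every large bundle to every small one. Their bottoms lie in $B_i$ and $B_0$, respectively. Let $i^*$ receive the large bundle at $(r_1,\dots,r_n)$.

Consider the profiles at which $i^*$ reports $r^*$ and each other agent $k$ reports $r_k$ or $P_k$. We first observe:
\begin{quote}
$(*)$ If $k$ reports $r_k$ and $i^*$ receives the large bundle, then all bundles in $k$'s menu lie in $B_0$.
\end{quote}
Indeed, $k$ receives no object of $H$, since $H$ meets no bottom. If she received some other $z\notin B_0$, she and $i^*$ would gain by exchanging $z$ for an object of $H$ that $i^*$ holds. So her bundle lies in $B_0$. By SP, every bundle in her menu lies in $B_0\cup B_k$ and is thus small. Since $B_k$ meets no other agent's bottom, $(*)$ follows.

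We show that $i^*$ receives the large bundle at all these profiles, by induction on the number of agents who report $P_k$. If there are none, her menu contains a large bundle by the choice of $i^*$. Otherwise, suppose that $i\ne i^*$ receives the large bundle. Then $i$ reports $r_i$, since otherwise she could switch to $r_i$ and keep a large bundle, contrary to the induction hypothesis. Take an agent $k\ne i^*$ who reports $P_k$. By the induction hypothesis and $(*)$, she receives a subset of $B_0$, which is nonempty because $\varphi$ is inclusive. Agent $i$ holds one of the $f+1$ objects of $B_i$ that $k$ prefers to every object of $B_0$. Exchanging it for one of $k$'s objects benefits both, contrary to PE.

By $(*)$, the menu of $i^*$ at $P_{-i^*}$ thus contains a superset of $O\setminus B_0$. A small bundle in this menu would lie in $W\subsetneq O\setminus B_0$, contrary to Fact~\ref{fact}. So $i^*$ receives the large bundle at $P$. The same argument applies to $P'$.

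\paragraph{Step 2: if $i^*$ is flat on $O$, each bundle in another agent's menu is a single object among the $nf$ worst objects of $i^*$.}
Let $X$ be in the menu of $k\ne i^*$, and let $E$ be the union of the bottoms of the agents other than $k$. By Step 1, all bundles in $k$'s menu lie in $E$. If she reports tiers $(O\setminus E,X)$, she receives $X$. As $|E|\le(n-1)f$, agent $i^*$ then holds some $y\notin E$ among her $nf+1$ worst objects. Agent $k$ prefers $y$ to $X$, so by PE agent $i^*$ does too. By flatness, the nonempty bundle $X$ is a single object that $i^*$ ranks below $y$.

\paragraph{Step 3: the menu of $i^*$ always contains every bundle of size $m-n+1$.}
Fix a set $T$ of $n-1$ objects. Call a preference \emph{friendly} if at most one object outside $T$, its \emph{exception}, is ranked above some object of $T$. Suppose that $O\setminus T$ is absent from the menu of $i^*$ at some reports of the others. Choose such reports with as many friendly preferences as possible. Let $i^*$ report a valuation that is flat on $O$ and ranks $T$ lowest and the exceptions highest.

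By Step 2, she receives $m-n+1$ objects. So she holds some $y\in T$, and some agent $k$ holds an object $z\notin T$. By Step 2, $z$ is not an exception. If $k$'s preference were friendly, both would gain by exchanging $y$ and $z$. So it is not friendly.

Let $k$ switch to a friendly preference that ranks $z$ first and $T$ next. Her menu consists of single objects, so she still receives $z$. Thus $i^*$ does not receive $O\setminus T$, although this is her best bundle among those that an inclusive rule can give her. So $O\setminus T$ is still absent from her menu, and the number of friendly preferences has increased. This is a contradiction.

By Step 3, monotonicity, and responsiveness, $i^*$ always receives her $m-n+1$ best objects. The other agents receive one object each. For each report of $i^*$, the rule that assigns these objects inherits SP and PE. \hfill$\blacksquare$

\section{Examples}\label{app:example}

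\begin{example}[A rule proving Proposition~\ref{prop:lower}]
Name the agents $a_1,\dots,a_s$, $c_1,\dots,c_s$, and $e_1,\dots,e_t$. Fix disjoint sets $X_1,\dots,X_s$ of $t$ objects each. The rule proceeds in at most $s$ rounds. Let $O_j$ be the set of objects that remain at the start of round $j$, with $O_1=O$.

Say that $a_j$ \emph{cedes} if she prefers $O_j\setminus X_j$ to every subset of $O_j$ that does not contain it. Say that $c_j$ \emph{insists} if she prefers $X_j$ to every subset of $O_j$ that does not contain it. Round $j$ is as follows.
\begin{itemize}
\item If $c_j$ insists, she receives $X_j$ when $a_j$ cedes and nothing otherwise. Agent $a_j$ receives nothing, and the procedure continues.
\item If $c_j$ does not insist, then $a_j$ receives her $|O_j|-t$ best objects in $O_j$, and the procedure stops. If $a_j$ cedes, the other $t$ objects form $X_j$ and go to $c_j$. Otherwise $e_1,\dots,e_t$ pick one each, in this order.
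\end{itemize}
If the procedure never stops, $e_1$ receives the remaining set $O_{s+1}$.

The rule satisfies SP. Agent $c_j$ receives $X_j$ if round $j$ is reached and $a_j$ cedes, and nothing otherwise, so her report does not affect her bundle. Agent $a_j$ affects neither $O_j$ nor whether the procedure stops in round $j$. If it stops there, she receives her best bundle of a fixed size, and otherwise nothing. The reports of $e_1,\dots,e_t$ matter only for their own picks.

The rule satisfies PE. Consider an allocation that everyone finds at least as good. Taking the rounds in order, each insisting agent who received $X_j$ must keep it. If the procedure never stops, $e_1$ must then keep $O_{s+1}$. If it stops in round $j$ and $a_j$ cedes, she must keep $O_j\setminus X_j$, and then $c_j$ must keep $X_j$. If it stops there and she does not cede, each of $e_1,\dots,e_t$ needs an object. Then $a_j$ must keep her bundle, and $e_1,\dots,e_t$ must in turn keep theirs. So the allocation is unchanged.

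Finally, let each $a_j$ have tiers $(O\setminus X_j,X_j)$ and each $c_j$ have first tier $X_j$. Then every $a_j$ cedes and every $c_j$ insists. The largest bundle has $m-st$ objects. \hfill$\diamond$
\end{example}

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Amanatidis, G., G. Birmpas, G. Christodoulou, and E. Markakis (2017). Truthful allocation mechanisms without payments: Characterization and implications on fairness. \emph{Proceedings of ACM EC 2017}. arXiv:1705.10706.
\item Babaioff, M., and N. Manaker Morag (2024). On truthful mechanisms without Pareto-efficiency: Characterizations and fairness. arXiv:2411.11131.
\item Barber\`a, S., and B. Peleg (1990). Strategy-proof voting schemes with continuous preferences. \emph{Social Choice and Welfare} 7, 31--38.
\item Chernulich, A., and M. B. Yenmez (2026). Who picks first? Compensatory fairness when equal division is impossible. arXiv:2611.09685.
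\item Coreno, J., and D. Feng (2024). Axioms for Top Trading Cycles in multi-object reallocation. arXiv:2404.04822.
\item Ehlers, L., and B. Klaus (2003). Coalitional strategy-proof and resource-monotonic solutions for multiple assignment problems. \emph{Social Choice and Welfare} 21, 265--280.
\item Hatfield, J. W. (2009). Strategy-proof, efficient, and nonbossy quota allocations. \emph{Social Choice and Welfare} 33, 505--515.
\item Klaus, B., and E. Miyagawa (2002). Strategy-proofness, solidarity, and consistency for multiple assignment problems. \emph{International Journal of Game Theory} 30, 421--435.
\item Ma, J. (1994). Strategy-proofness and the strict core in a market with indivisibilities. \emph{International Journal of Game Theory} 23, 75--83.
\item Momi, T. (2017). Efficient and strategy-proof allocation mechanisms in economies with many goods. \emph{Theoretical Economics} 12, 1267--1306.
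\item Momi, T. (2020). Efficient and strategy-proof allocation mechanisms in many-agent economies. \emph{Social Choice and Welfare} 55, 325--367.
\item Monte, D., and N. Tumennasan (2015). Centralized allocation in multiple markets. \emph{Journal of Mathematical Economics} 61, 74--85.
\item P\'apai, S. (2000). Strategyproof multiple assignment using quotas. \emph{Review of Economic Design} 5, 91--105.
\item P\'apai, S. (2001). Strategyproof and nonbossy multiple assignments. \emph{Journal of Public Economic Theory} 3, 257--271.
\item Rochet, J.-C. (1987). A necessary and sufficient condition for rationalizability in a quasi-linear context. \emph{Journal of Mathematical Economics} 16, 191--200.
\item Satterthwaite, M. A., and H. Sonnenschein (1981). Strategy-proof allocation mechanisms at differentiable points. \emph{Review of Economic Studies} 48, 587--597.
\item Schummer, J. (1997). Strategy-proofness versus efficiency on restricted domains of exchange economies. \emph{Social Choice and Welfare} 14, 47--56.
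\item Serizawa, S., and J. A. Weymark (2003). Efficient strategy-proof exchange and minimum consumption guarantees. \emph{Journal of Economic Theory} 109, 246--263.
\item S\"onmez, T. (1999). Strategy-proofness and essentially single-valued cores. \emph{Econometrica} 67, 677--689.
\item Thomson, W. (2016). Non-bossiness. \emph{Social Choice and Welfare} 47, 665--696.
\item Zhou, L. (1991). Inefficiency of strategy-proof allocation mechanisms in pure exchange economies. \emph{Social Choice and Welfare} 8, 247--254.
\end{list}

\end{document}
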